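\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[]{Almost global existence for 2D water waves over a variable bottom}
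\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study space-periodic two-dimensional gravity-capillary water waves over a bottom which is not flat. For almost every value of the surface tension and almost every smooth bottom topography, we prove that sufficiently regular data of size $\epsilon$ generate solutions which remain of size $\epsilon$ for times $\epsilon^{-M}$, with $M$ arbitrary. The topography is not assumed to be small. A variable bottom splits each double linear frequency by an exponentially small amount which is not explicit. We control the resulting small divisors by a quantitative version of the shape derivative argument that Haus and Pasquali used in a controllability problem.

We also obtain almost global existence for even waves over every smooth even bottom, again for almost every value of the surface tension.
\end{abstract}

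\maketitle

\tableofcontents

\section{Introduction} \label{sec:intro}

On a compact domain waves do not disperse, and the lifespan of small solutions of a Hamiltonian PDE depends on the resonances among its linear frequencies. One speaks of \emph{almost global existence} when, for every $M$, sufficiently regular data of size $\epsilon$ give solutions of size $\epsilon$ up to time $\epsilon^{-M}$. Results of this kind were obtained first for semilinear equations (see \cite{BG}, and more recently \cite{BBGI}), and later for quasilinear ones \cite{De}.

For periodic water waves, lifespans beyond the time $\epsilon^{-1}$ of the local theory are proved for instance in \cite{IT,IP,BFF,BFP}. Almost global existence for two-dimensional gravity-capillary waves, for almost every surface tension, is due to Berti and Delort \cite{BD} for even data subject to a reversibility condition, and to Berti, Maspero and Murgante \cite{BMM} for general data, also with constant vorticity. In all these works the bottom is flat or the depth is infinite, so that the equations are invariant under translations. Over a variable bottom the Cauchy problem is well understood \cite{La05,ABZ,La13,Pa}, and so are times of order $\epsilon^{-1}$ \cite{AL,MG}. To our knowledge no longer lifespan was known for a fixed non-flat periodic bottom.\\

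In this paper we prove almost global existence over a variable bottom. The result holds for almost every surface tension and almost every smooth topography, with respect to product measures on its Fourier coefficients. The only geometric assumption is that the bottom stays below the surface at rest.

The main new difficulty is spectral. Over a flat bottom the linear frequencies are explicit and double. Over a variable bottom they form pairs $\omega_{2n-1}\le\omega_{2n}$, whose splitting is $O(e^{-cn})$ and is an unknown function of the surface tension. By moving the surface tension one can keep a combination of flat-bottom frequencies with indices up to $N$ larger than a negative power of $N$. However, the splitting of a pair with $n$ of order $\log N$ has the same size, and it may cancel such a combination.

To deal with this we use an idea of Haus and Pasquali. In their work on controllability \cite[Lemma 6.4]{HP}, the bottom itself serves as a parameter: the shape derivative of the Dirichlet--Neumann operator shows that finitely many frequencies can be separated by perturbing the topography. We need this for infinitely many pairs, and with estimates. We replace the unique continuation step of \cite{HP} by an identity which moves the shape derivative from the bottom to the surface. It gives a deformation of size $e^{Cn}$ that opens the $n$-th pair and almost fixes all other frequencies (Lemma \ref{lem:split}). For $n\lesssim\log N$ this cost is polynomial in $N$, which is enough.

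The second difficulty is that the equations are quasilinear. We separate low and high modes at a frequency depending on $\epsilon$, as was done for semilinear equations in \cite{BFG,BBGI}. Low modes are handled by a finite-dimensional Birkhoff normal form. High modes are tested against WKB solutions of the linearized system, whose phases are those of \cite{AB,ABH,HP}. This yields quantities conserved up to any negative power of the frequency, without small divisors. The mechanism is the conservation of wave action \cite{BrG}, and it is related to adiabatic theory for operators with growing gaps \cite{Ne}.\\

We also treat even waves over an even bottom. In this class there are no pairs, and the result holds for \emph{every} smooth topography.\\

\emph{Structure of the paper.} Secs. \ref{subsec:model} and \ref{subsec:bottoms} introduce the equations and the measures on topographies, and Sec. \ref{sec:main} contains the statements. Sec. \ref{sec:DNO} is devoted to the Dirichlet--Neumann operator, and Sec. \ref{sec:freq} to the linear frequencies. The small divisors are estimated in Sec. \ref{sec:NR}. Low and high modes are controlled in Secs. \ref{sec:low} and \ref{sec:high}, and the two bounds are combined in Sec. \ref{sec:proof}. The even case is in Sec. \ref{sec:even}. Two appendices collect elementary lemmas.

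\subsection{The model with general bottom topography} \label{subsec:model}

Let $\T=\R/2\pi\Z$ and $D=-\ii\partial_x$. Integrals in $x$ are taken with respect to $\mathrm{d}x/2\pi$. We write $\av f$ for the mean of $f$, $f_k$ or $\hat f(k)$ for its Fourier coefficients, and $(f,f')=\av{f\overline{f'}}$.

Fix $h>0$. A real function $\beta\in C^\infty(\T)$ is an \emph{admissible} bottom if
\[
d(\beta):=h-\max\beta>0 .
\]
The fluid occupies $D_{\eta,\beta}=\{-h+\beta(x)<y<\eta(x)\}$. Let $\varphi$ be the harmonic function in $D_{\eta,\beta}$ which equals $\psi$ on the surface and has zero normal derivative on the bottom. Then $G(\eta,\beta)\psi:=(\varphi_y-\eta_x\varphi_x)|_{y=\eta}$. With gravity $g>0$ and surface tension $\kappa>0$, the equations are
\begin{equation} \label{eq:WW}
\begin{cases}
\eta_t=G(\eta,\beta)\psi,\\[1mm]
\psi_t=-g\eta+\kappa\Big(\dfrac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)_x-\dfrac{\psi_x^2}{2}+\dfrac{(G(\eta,\beta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)} .
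\end{cases}
\end{equation}
The mean of $\eta$ is conserved, and the mean of $\psi$ plays no role. We therefore subtract the mean from the second equation and write \eqref{eq:WW} as $u_t=F(u)$, for $u=(\eta,\psi)$ in the space of pairs with zero mean
\[
Z^s:=H_0^{s+1/2}(\T)\times H^s_0(\T),\qquad \|u\|_s^2:=\sum_{k\ne0}|k|^{2s}\big(|k||\eta_k|^2+|\psi_k|^2\big).
\]
The system is Hamiltonian: $\Omega(F(u),\cdot)=\mathrm d\cH(u)$, where
\begin{gather*}
\Omega(u,u')=\av{\eta\psi'-\psi\eta'},\\
\cH=\tfrac12\av{\psi\, G(\eta,\beta)\psi}+\tfrac g2\av{\eta^2}+\kappa\av{\sqrt{1+\eta_x^2}-1}.
\end{gather*}
We extend $\Omega$ bilinearly to complex pairs. We use local well-posedness in the following standard form (see \cite{ABZ}, \cite[Ch. 9]{La13}, and \cite{Pa} for the periodic problem with a general bottom).
\begin{itemize}
\item[(LWP)] If $\beta$ is admissible and $s$ is large enough, there are $\varrho_*,T_*>0$ such that each $u_0$ with $\|u_0\|_s\le\varrho_*$ generates a unique solution in $C([-T_*,T_*];Z^s)$.
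\end{itemize}

\subsection{Measures on bottom topographies} \label{subsec:bottoms}

A \emph{weight} is an even function $\varpi:\Z\to[1,\infty)$ which grows faster than every power and satisfies $\varpi(p+p')\le\varpi(p)\varpi(p')$. Examples are $\exp(a|p|^{b})$ with $a>0$ and $0<b\le1$. Let $e_0=1$, and $e_p=\cos px$, $e_{-p}=\sin px$ for $p\ge1$. Given $R>0$, set
\begin{equation} \label{eq:cube}
\beta_\theta:=\sum_{p\in\Z}\frac{\theta_p}{\varpi(p)}\,e_p,\qquad \theta\in[-R,R]^{\Z}.
\end{equation}
We denote by $\mathbb P$ the product of the uniform probability measures on $[-R,R]$, and also the induced measure on bottoms.

\section{Main results} \label{sec:main}

\begin{theorem} \label{thm:main}
Let $g,h,R>0$ and let $\varpi$ be a weight. There is a set $\mathcal K\subset(0,\infty)$ of full Lebesgue measure such that, for every $\kappa\in\mathcal K$ and $\mathbb P$-almost every admissible bottom $\beta$, the following holds.

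For every $M\in\N$ there is $s_0$ such that for every $s\ge s_0$ there are $\epsilon_0,C>0$ with this property: if $0<\epsilon\le\epsilon_0$ and $\|u_0\|_s\le\epsilon$, then \eqref{eq:WW} has a unique solution
\[
u\in C([-\epsilon^{-M},\epsilon^{-M}];Z^s),\qquad u(0)=u_0,
\]
and $\|u(t)\|_s\le C\epsilon$ for all $|t|\le\epsilon^{-M}$.
\end{theorem}

The proof occupies Secs. \ref{sec:DNO}--\ref{sec:proof}.

\begin{remark}
The number $R$ is arbitrary, and every trigonometric polynomial lies in the support of $\mathbb P$ when $R$ is large. Hence, for almost every $\kappa$, the bottoms covered by Theorem \ref{thm:main} are $C^\infty$-dense among the admissible ones. The exceptional sets are only needed for the condition in Definition \ref{def:NR}. We do not know whether the exceptional set of bottoms can be removed in general.
\end{remark}

Under a symmetry assumption it can be removed.

\begin{theorem} \label{thm:even}
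Let $g,h>0$, and let $\beta$ be any even admissible bottom. For almost every $\kappa>0$, the conclusion of Theorem \ref{thm:main} holds for all even data $u_0$.
\end{theorem}

Theorem \ref{thm:even} is proved in Sec. \ref{sec:even}. Even solutions describe waves in a basin with vertical walls at $x=0$ and $x=\pi$.

\begin{remark} \label{rem:scale}
The change of variables $t'=\sqrt\kappa\,t$, $\psi'=\psi/\sqrt\kappa$ turns $(g,\kappa)$ into $(g/\kappa,1)$. From now on we take $\kappa=1$, and we prove the theorems for almost every $g>0$.
\end{remark}

\section{The Dirichlet--Neumann operator} \label{sec:DNO}

In this section $0<d\le d(\beta)$, and the constants depend on $\beta$ only through $d$. We write $G_0=G_0(\beta):=G(0,\beta)$. Recall that $(G(\eta,\beta)\psi,\psi)$ is the minimum of the Dirichlet integral over $D_{\eta,\beta}$ among functions equal to $\psi$ on the surface.

\subsection{Comparison with $|D|$ and analyticity}

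\begin{lemma} \label{lem:bracket}
Let $\eta$ be a real trigonometric polynomial and let $\delta>0$. Assume that $|\eta'|\le\frac12$ and $|\eta|\le d-\delta$ on the strip $|\Im\zeta|\le\delta$. Then $G(\eta,\beta)\ge|D|\tanh(\delta|D|)$, and
\begin{equation} \label{eq:bracket}
\big|\big((G(\eta,\beta)-|D|)f,f'\big)\big|\le\delta^{-1}\|e^{-\delta|D|/2}f\|_{L^2}\|e^{-\delta|D|/2}f'\|_{L^2}.
\end{equation}
In particular this holds for $G_0$ with $\delta=d$.
\end{lemma}

\begin{proof}
The map $\zeta\mapsto\zeta+\ii\eta(\zeta)$ is conformal and injective on the strip. It sends $x\in\R$ to the point of the surface with abscissa $x$, and it sends $\{-\delta<\Im\zeta<0\}$ into the fluid. The Dirichlet integral is conformally invariant.

Restricting the minimizer to the image of this half-strip gives the lower bound. For an upper bound, take the harmonic function on the half-strip equal to $f$ on the top and to $\av f$ on the lower side, and extend it by the constant $\av f$. This gives $(G(\eta,\beta)f,f)\le\sum_{k\ne0}|k|\coth(\delta|k|)|f_k|^2$. Both $1-\tanh t$ and $\coth t-1$ are at most $e^{-t}/t$. So \eqref{eq:bracket} holds for $f=f'$, and the general case follows because $G(\eta,\beta)-|D|$ is symmetric.
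\end{proof}

Let $H^{\sigma,\delta}$ be the space with norm $\|e^{\delta|D|}f\|_{H^\sigma}$, and define $Z^{s,\delta}$ in the same way. For $\sigma\ge1$, $H^{\sigma,\delta}$ is an algebra, with a constant independent of $\delta\geq0$. Set
\[
B(u):=\frac{G(\eta,\beta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V(u):=\psi_x-B(u)\eta_x,\qquad \sfc(u):=(1+\eta_x^2)^{-3/2}.
\]
Analyticity of $G$ is classical (see \cite[App. A]{La13}, and \cite{BMV} for analytic norms). We include a proof of the version that we need.

\begin{proposition} \label{prop:anal}
Let $s\ge3$ and $0\le\delta\le d/4$. On a ball around $0$ in the complexification of $Z^{s,\delta}$, the map $F$ is holomorphic and bounded with values in $Z^{s-3/2,\delta}$. The same holds for $B,V,\sfc$, with values in $H^{s-1,\delta}$. The radius and the bounds do not depend on $\delta$.
\end{proposition}

\begin{proof}
It suffices to prove that $\eta\mapsto G(\eta,\beta)$ is holomorphic and bounded from a ball of $H^{s+1/2,\delta}$ to the bounded operators $H^{s,\delta}\to H^{s-1,\delta}$.

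Let $\chi(y)=(1+2y/d)_+$. The map $(x,y)\mapsto(x,y+\chi(y)\eta(x))$ sends $D_{0,\beta}$ onto $D_{\eta,\beta}$. It turns the Dirichlet integral into $\int(I+Q)\nabla\varphi\cdot\nabla\varphi$, where
\[
Q=\begin{pmatrix}\chi'\eta&-\chi\eta_x\\ -\chi\eta_x&\dfrac{\chi^2\eta_x^2-\chi'\eta}{1+\chi'\eta}\end{pmatrix}
\]
vanishes outside $S=\T\times(-d/2,0)$. Let $E\psi$ be the gradient of the potential for $\eta=0$. Let $\pi_0$ be the orthogonal projection of $L^2(D_{0,\beta})^2$ onto the gradients of functions vanishing at $y=0$. The weak formulation says that $\nabla\varphi-E\psi$ is in the range of $\pi_0$, and that $\pi_0(I+Q)\nabla\varphi=0=\pi_0E\psi$. Hence $\nabla\varphi=(I+\pi_0Q)^{-1}E\psi$, and
\begin{equation} \label{eq:series}
G(\eta,\beta)=G_0+E^*Q(I+\pi_0Q)^{-1}E .
\end{equation}

Let $Y=L^2((-d/2,0);H^{s-1/2,\delta})^2$. Multiplication by $Q$ on $Y$ is holomorphic in $\eta$, with norm $O(\|\eta\|_{H^{s+1/2,\delta}})$, and $G_0$ is controlled by \eqref{eq:bracket}. It remains to bound the operators $1_SE:H^{s,\delta}\to Y$, $1_S\pi_01_S:Y\to Y$ and $E^*1_S:Y\to H^{s-1,\delta}$.

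Their analogues $E_\infty=\nabla e^{y|D|}$, $\pi_\infty$, $E_\infty^*$ for infinite depth are bounded for $s=\frac12$, $\delta=0$. They commute with Fourier multipliers in $x$, so they are bounded for all $s,\delta$. Each of $(E-E_\infty)\psi$ and $(\pi_0-\pi_\infty)1_Sf$ is the gradient of a function which is harmonic in $\T\times(-d,0)$ and vanishes at $y=0$. The $k$-th mode of such a function is a multiple of $\sinh(ky)$ for $k\neq0$, so restriction to $S$ gains a factor $e^{-d|k|/2}$ in $L^2$. This bounds the first two operators. Finally, by orthogonality and \eqref{eq:bracket},
\begin{equation} \label{eq:EE}
\|(E-E_\infty)\psi\|^2_{L^2(D_{0,\beta})}\le\big((|D|-G_0)\psi,\psi\big)\le d^{-1}\|e^{-d|D|/2}\psi\|_{L^2}^2 .
\end{equation}
By duality $(E-E_\infty)^*$ maps $L^2$ into $H^{0,d/2}$, which bounds the third operator.
\end{proof}

\subsection{Shape derivatives}

The derivative of $G(\eta,\beta)\psi$ with respect to $\eta$, in the direction $\dot\eta$, is $-G(\eta,\beta)(B\dot\eta)-(V\dot\eta)_x$; see \cite{La05} and \cite[Ch. 3]{La13}. For real functions $B,V,\sfc$ and a real symmetric operator $G$, define
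\begin{equation} \label{eq:L}
\cL[G;B,V,\sfc]\begin{pmatrix}\dot\eta\\ \dot\psi\end{pmatrix}:=
\begin{pmatrix}G(\dot\psi-B\dot\eta)-(V\dot\eta)_x\\
BG(\dot\psi-B\dot\eta)-V\dot\psi_x-(g+BV_x)\dot\eta+(\sfc\dot\eta_x)_x\end{pmatrix}.
\end{equation}
Differentiating \eqref{eq:WW} gives $F'(u)=\cL[G(\eta,\beta);B(u),V(u),\sfc(u)]$, up to a constant in the second component. An integration by parts shows that every operator of the form \eqref{eq:L} satisfies
\begin{equation} \label{eq:Ham}
\Omega(\cL w,w')+\Omega(w,\cL w')=0 .
\end{equation}

We now vary the bottom.

\begin{lemma} \label{lem:bottom}
\begin{itemize}
\item[i.] The map $b\mapsto G_0(\beta+b)-G_0(\beta)$ is holomorphic and bounded from a ball of $C^1(\T;\mathbb C)$ to the bounded operators $H^{-1}\to H^1$. The radius and the bound depend only on $d$.
\item[ii.] Let $\Xi=\Xi_1+\ii\Xi_2$ be an entire $2\pi$-periodic function of $x+\ii y$ which is real for $y=0$, and let $b_\Xi:=(\Xi_2-\beta_x\Xi_1)|_{y=-h+\beta}$. For smooth real $\psi$,
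\begin{equation} \label{eq:Rellich}
\big(\partial_\beta G_0[b_\Xi]\psi,\psi\big)=2\av{\Xi|_{y=0}\,\psi_x\,G_0\psi}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
i. Use \eqref{eq:series} with $b$ in place of $\eta$, and with a function $\chi$ equal to $0$ for $y\ge-d/2$ and to $1$ for $y\le-d$. Now $\|Q\|_{L^\infty}\le C\|b\|_{C^1}$, and $Q$ is supported in $y\le-d/2$. On this region $\|E\psi\|_{L^2}\le C\|\psi\|_{H^{-1}}$, by \eqref{eq:EE} and the formula for $E_\infty$.

ii. Hadamard's formula (see \cite[Ch. 3]{La13} and the proof of \cite[Lemma 6.4]{HP}) reads
\[
(\partial_\beta G_0[b]\psi,\psi)=-\av{b\,|\nabla\varphi|^2|_{y=-h+\beta}} .
\]
Regard $\Xi$ as a vector field. By the Cauchy--Riemann equations, the Rellich field $2(\Xi\cdot\nabla\varphi)\nabla\varphi-|\nabla\varphi|^2\Xi$ has zero divergence. Its outward flux is $2\av{\Xi\psi_xG_0\psi}$ through the surface and $\av{b_\Xi|\nabla\varphi|^2}$ through the bottom.
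\end{proof}

\section{The linear frequencies} \label{sec:freq}

The linearization of \eqref{eq:WW} at $0$ is $\eta_t=G_0\psi$, $\psi_t=-P\eta$, where $P:=g+D^2$. Its frequencies $0<\omega_1\le\omega_2\le\cdots$ are the square roots of the eigenvalues of
\[
\cA:=P^{1/2}G_0(\beta)P^{1/2}\qquad\text{on }L^2_0(\T).
\]
Let $(f_j)_{j\ge1}$ be any corresponding real orthonormal eigenbasis. We put
\begin{gather*}
n(j):=\lceil j/2\rceil,\qquad \omega_n^\infty:=\sqrt{n(g+n^2)},\\
\bar\omega_n:=\tfrac12(\omega_{2n}+\omega_{2n-1}),\qquad \gamma_n:=\tfrac12(\omega_{2n}-\omega_{2n-1}).
\end{gather*}
See \cite{CGLS} for the corresponding gaps of $G_0(\beta)$ when $\beta$ is small.

\begin{lemma} \label{lem:spec}
Let $d>0$ and let $I\subset(0,\infty)$ be a compact interval. There are $c,C,n_*>0$ such that, for $g\in I$ and $d(\beta)\ge d$:
\begin{itemize}
\item[i.] $\omega_1^2\ge\tanh d$ and $|\omega_j-\omega^\infty_{n(j)}|\le Ce^{-cn(j)}$;
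\item[ii.] $|\hat f_j(k)|\le Ce^{-c(n(j)+|k|)}$ whenever $|k|\ne n(j)$;
\item[iii.] for $n\ge n_*$, $\bar\omega_n$ is analytic in $g$, and $|\partial_g^i(\bar\omega_n-\omega_n^\infty)|\le C_ie^{-cn}$ for all $i$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound on $\omega_1$ follows from Lemma \ref{lem:bracket}. Let $g$ range over a compact complex neighbourhood of $I$ in $\{\Re g>0\}$. By \eqref{eq:bracket}, $\cA=P|D|+\mathcal R$, where the Fourier matrix of $\mathcal R$ satisfies $|\mathcal R_{kk'}|\le Ce^{-c(|k|+|k'|)}$ with $c=d/4$. In particular $\|\mathcal R\|\le C_0$.

The double eigenvalue $(\omega_n^\infty)^2$ of the normal operator $P|D|$ is at distance at least $n^2$ from the others. So, for large $n$, exactly two eigenvalues of $\cA$ lie within $C_0$ of it, and the sum of their square roots is holomorphic in $g$. For real $g$ they are $\omega_{2n-1}^2$ and $\omega_{2n}^2$, by the min-max principle.

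Let $\mu$ be one of them, with normalized eigenfunction $f$, and let $\mathsf s=\sum_ke^{-c|k|}|f_k|$. The eigenvalue equation gives
\[
\big|\mu-(\omega_{|k|}^\infty)^2\big|\,|f_k|\le Ce^{-c|k|}\mathsf s .
\]
Therefore $\mathsf s\le2e^{-cn}+Cn^{-2}\mathsf s$, and $\mathsf s\le4e^{-cn}$ for large $n$. The same inequality now yields ii and, taking $|k|=n$, also $|\mu-(\omega_n^\infty)^2|\le Ce^{-2cn}$. This proves i for large $n$, and iii follows by Cauchy's estimates. For the remaining $n$ the eigenvalues are bounded, and i, ii follow by increasing $C$.
\end{proof}

For real $b\in C^1$ set
\[
\dot\omega_j[b]:=\frac{(\partial_\beta\cA[b]f_j,f_j)}{2\omega_j}.
\]
By Lemma \ref{lem:bottom}, $|\dot\omega_j[b]|\le C\|b\|_{C^1}$. The next lemma is our quantitative counterpart of the splitting argument of \cite{HP}.

\begin{lemma} \label{lem:split}
Under the assumptions of Lemma \ref{lem:spec}, for every large $n$ there is $\xi\in\mathbb C$ with $|\xi|=1$ such that the function $\Xi(z)=\xi e^{2\ii nz}+\bar\xi e^{-2\ii nz}$ satisfies
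\[
\big|\dot\omega_j[b_\Xi]-n\omega_n^\infty(\delta_{j,2n}-\delta_{j,2n-1})\big|\le Ce^{-cn/2}\qquad\text{for all }j\ge1 .
\]
The constants and the threshold for $n$ depend only on $I$ and $d$.
\end{lemma}

\begin{proof}
We have $G_0P^{1/2}f_j=\omega_j^2P^{-1/2}f_j$, so \eqref{eq:Rellich} gives
\[
\dot\omega_j[b_\Xi]=\omega_j\av{\Xi\,(P^{1/2}f_j)_x\,P^{-1/2}f_j}.
\]
Let $n'=n(j)$ and write $f_j=a_je^{\ii n'x}+\bar a_je^{-\ii n'x}+\tilde f_j$. By Lemma \ref{lem:spec}, $|\hat f_j(k)|\le Ce^{c(n'-|k|)/2}$ for all $k$. Hence the terms containing $\tilde f_j$ contribute at most
\[
C\omega_je^{-cn'/2}\sum_{k+k'=2n}(1+|k|)^2e^{-c(|k|+|k'|)/2}\le Ce^{-cn/2}.
\]
The remaining term is $0$ if $n'\ne n$, and $2n\omega_j\Re(\ii a_j^2\bar\xi)$ if $n'=n$. Orthonormality gives
\[
|a_{2n}|^2,\ |a_{2n-1}|^2=\tfrac12+O(e^{-cn}),\qquad \Re(a_{2n}\bar a_{2n-1})=O(e^{-cn}).
\]
Thus $a_{2n-1}^2=-a_{2n}^2+O(e^{-cn})$, and we take $\xi=\ii a_{2n}^2/|a_{2n}|^2$.
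\end{proof}

\section{Non-resonance} \label{sec:NR}

For a finitely supported integer sequence $k=(k_j)_{j\ge1}$, $k\ne0$, let $|k|=\sum|k_j|$ and $N(k)=\max\{n(j):k_j\ne0\}$. Put
\[
m_n=k_{2n}+k_{2n-1},\qquad l_n=k_{2n}-k_{2n-1},
\]
so that $k\cdot\omega=m\cdot\bar\omega+l\cdot\gamma$ and $|m|,|l|\le|k|$.

\begin{definition} \label{def:NR}
The pair $(g,\beta)$ is \emph{non-resonant} if for every $r$ there are $n_1$ and $\tau$ such that
\[
|k\cdot\omega|\ge N(k)^{-\tau}
\]
whenever $|k|\le r$ and $m_n\ne0$ for some $n\ge n_1$.
\end{definition}

Resonances among the first modes, and inside a pair, are allowed.

\subsection{Varying the gravity}

We first treat the combinations in which only finitely many of the $\gamma_n$ may occur.

\begin{lemma} \label{lem:varyg}
Let $\beta$ be admissible, and let $r,n_0\in\N$. For almost every $g>0$ there are $n_1,\tau$ with the following property. Let $m,l$ be integer sequences with $|m|,|l|\le r$, such that $l_n=0$ for $n\ge n_0$ and $N:=\max\{n:m_n\ne0\}\ge n_1$. Then
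\[
|m\cdot\bar\omega+l\cdot\gamma|\ge N^{-\tau}.
\]
\end{lemma}

\begin{proof}
Write $\Phi(g)=m\cdot\bar\omega+l\cdot\gamma$. By Rellich's theorem \cite[Ch. VII]{Ka}, the frequencies are described by countably many real-analytic functions of $g>0$. So every $g_0$ outside a countable set has two properties. Each $\omega_j$ is analytic near $g_0$; and each finite rational combination of the $\omega_j$ either is constant near $g_0$ or has non-zero derivative at $g_0$. Fix such a $g_0$, in the interior of a compact interval $I$. It is enough to prove the lemma for almost every $g$ in a neighbourhood of $g_0$. By Lemma \ref{lem:spec},
\begin{equation} \label{eq:dersmall}
|\partial_g^i\bar\omega_n|\le Cn^{-1/2}\quad\text{on }I,\qquad 1\le i\le r+1,\quad n\ge n_*.
\end{equation}

\smallskip\noindent\textbf{Step 1.} \emph{There is $K_0\ge\max(n_0,n_*)$ such that, if $m\ne0$ is supported in $[K_0,N]$ and $|m|\le r$, then}
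\begin{equation} \label{eq:nondeg}
\max_{1\le i\le r}|\partial_g^i(m\cdot\bar\omega)|\ge N^{-5r}\quad\text{on }I .
\end{equation}
Let $\nu_1<\nu_2<\cdots$ be the support of $m$. Let $N'$ be the first $\nu_i$ with $\nu_{i+1}>\nu_i^{10r}$, or the last one if there is none. Then $N'\le\nu_1^{(10r)^r}$.

With $x_n=(g+n^2)^{-1}$ we have $\partial_g^i\omega_n^\infty=c_i\sqrt{nx_n}\,x_n^{i-1}$, where $c_i\ne0$. Moreover $|x_n-x_{n'}|\ge c(N')^{-4}$ for distinct $n,n'\le N'$. As in the usual Vandermonde argument, we combine the derivatives using the coefficients of the polynomial $\prod(x-x_{\nu_i})$, the product being over $\nu_i<N'$. This gives
\[
\max_{1\le i\le r}\Big|\partial_g^i\sum_{n\le N'}m_n\omega_n^\infty\Big|\ge c(N')^{-4r}.
\]
Replacing $\omega_n^\infty$ by $\bar\omega_n$ costs $O(e^{-c\nu_1})$. By \eqref{eq:dersmall}, the indices $n>N'$ contribute $O((N')^{-5r})$. This proves \eqref{eq:nondeg} when $K_0$ is large.

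\smallskip\noindent\textbf{Step 2.} We define $K_0<K_1<\dots<K_{r+1}$ inductively. There are finitely many combinations $m\cdot\bar\omega+l\cdot\gamma$ with $|m|,|l|\le r$ and all indices below $K_i$. So there are $\delta_i>0$ and a compact interval $U_i\subset I$ around $g_0$ on which each of them is analytic, and is either constant or has derivative at least $2\delta_i$ in modulus. Choose $K_{i+1}$ so that $r|\partial_g\bar\omega_n|\le\delta_i$ on $I$ for $n\ge K_{i+1}$. Let $U=\bigcap_{i\le r}U_i$.

Suppose that $N\ge K_{r+1}$. One of the $r+1$ intervals $[K_i,K_{i+1})$ misses the support of $m$. Split $\Phi$ into the part with indices below $K_i$ and the rest. If the first part is not constant, then $|\Phi'|\ge\delta_i$ on $U$. If it is constant, Step 1 applies to the rest. In both cases, for $N$ large,
\[
\max_{1\le i\le r}|\Phi^{(i)}|\ge N^{-5r},\qquad\max_{1\le i\le r+1}|\Phi^{(i)}|\le C\qquad\text{on }U .
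\]

\smallskip\noindent\textbf{Step 3.} By Lemma \ref{lem:sub1}, the set $\{g\in U:|\Phi|<N^{-\tau}\}$ has measure at most $CN^{5r+5-\tau/r}$. For each $N$ there are $O(N^r)$ pairs $(m,l)$, so these measures are summable for large $\tau$. By the Borel--Cantelli lemma, for almost every $g\in U$ only finitely many pairs violate the estimate. We exclude them by increasing $n_1$.
\end{proof}

\subsection{Varying the bottom}

\begin{lemma} \label{lem:varyb}
Let $g,d>0$ and $r\in\N$, and let $\Theta=\{\theta\in[-R,R]^{\Z}:d(\beta_\theta)\ge d\}$. There is $n_0$ such that for every $A\in\N$ there is $\tau$ with the following property. For almost every $\theta\in\Theta$, the bound $|k\cdot\omega|\ge N(k)^{-\tau}$ holds for all but finitely many $k$ such that
\begin{equation} \label{eq:caseB}
|k|\le r,\qquad l_n\ne0\ \text{ for some }\ n_0\le n\le A\log N(k).
\end{equation}
\end{lemma}

\begin{proof}
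Fix $k$ and $n$ as in \eqref{eq:caseB}, and put $N=N(k)$ and $\Phi(\theta)=k\cdot\omega$. The constants below depend only on $g,h,d,r,R,\varpi$. The set $\Theta$ is convex, so it meets each coordinate line in an interval.

\smallskip\noindent\textbf{Step 1: regularity along coordinate lines.} By Lemma \ref{lem:bottom}, the first two derivatives of $\cA$ with respect to $\theta_p$ are bounded on $L^2$, uniformly in $p$ and $\theta\in\Theta$. By Ky Fan's principle, $\omega_1^2+\dots+\omega_j^2$ is the minimum of $\sum_{i\le j}(\cA v_i,v_i)$ over orthonormal families. As a function of $\theta_p$ it is therefore $Cj$-Lipschitz, and it becomes concave after subtracting $Cj\theta_p^2$. Taking differences and using $\omega_1^2\ge\tanh d$, we find that $\Phi$ is Lipschitz on each coordinate interval, with
\begin{equation} \label{eq:BV}
\sup|\partial_{\theta_p}\Phi|+\operatorname{Var}(\partial_{\theta_p}\Phi)\le CN .
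\end{equation}

By Fubini's theorem, at almost every $\theta\in\Theta$ all the derivatives $\partial_{\theta_p}\omega_j$ exist. Fix such a point and an eigenspace of $\cA$. The right and left derivatives of the lowest eigenvalue issuing from it are the extreme eigenvalues of the compression of $\partial_{\theta_p}\cA$ to the eigenspace. They agree, so the compression is scalar. It follows that
\[
\partial_{\theta_p}\Phi=\frac{\ell(e_p)}{\varpi(p)},\qquad\text{where}\quad \ell(b):=\sum_jk_j\dot\omega_j[b].
\]

\smallskip\noindent\textbf{Step 2: a lower bound for one derivative.} Take $\Xi$ from Lemma \ref{lem:split}. If $n_0$ is large, then
\[
|\ell(b_\Xi)|\ge|l_n|\,n\omega_n^\infty-Cre^{-cn/2}\ge1 .
\]
The norm $\|f\|_*=\sum_p\varpi(p)^{1/2}|f_p|$ is submultiplicative, and $\|\beta_\theta\|_*+\|\partial_x\beta_\theta\|_*\le C$. On the bottom, $e^{\pm2\ii nz}=(e^{\pm\ii x})^{2n}e^{\pm2n(h-\beta_\theta)}$. Hence $b_\Xi=\sum_pb_pe_p$ with $\sum_p\varpi(p)^{1/2}|b_p|\le e^{Cn}$. Consequently some $p$ satisfies
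\[
|\ell(e_p)|\ge e^{-Cn}\varpi(p)^{1/2}.
\]
On the other hand $|\ell(e_p)|\le C(1+|p|)\le C\varpi(p)^{1/4}$. Comparing the two bounds, we get $|p|+\varpi(p)\le e^{C'n}$. Since $n\le A\log N$, there is a constant $C_1$ such that, at almost every $\theta\in\Theta$,
\begin{equation} \label{eq:grad}
|\partial_{\theta_p}\Phi|\ge N^{-C_1A}\qquad\text{for some }|p|\le N^{C_1A}.
\end{equation}

\smallskip\noindent\textbf{Step 3: measure estimate.} For each $|p|\le N^{C_1A}$, apply Lemma \ref{lem:sub2} in the variable $\theta_p$ and integrate over the other variables. By \eqref{eq:BV} and \eqref{eq:grad},
\[
\mathbb P\{\theta\in\Theta:|\Phi|<N^{-\tau}\}\le CN^{1+3C_1A-\tau}.
\]
There are $O(N^r)$ sequences $k$ with $|k|\le r$ and $N(k)=N$. We take $\tau=r+3+3C_1A$ and conclude by the Borel--Cantelli lemma.
\end{proof}

\begin{proposition} \label{prop:NR}
For almost every $g>0$, the pair $(g,\beta)$ is non-resonant for $\mathbb P$-almost every admissible $\beta$.
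\end{proposition}

\begin{proof}
The $\omega_j$ are continuous in $(g,\theta)$, so the conclusions of Lemmas \ref{lem:varyg} and \ref{lem:varyb} define Borel sets. By Fubini's theorem, almost every $(g,\theta)$ with $\beta_\theta$ admissible satisfies both, for all integer values of $r,n_0,A,1/d$ to which they apply.

Given $r$, take $n_0$ from Lemma \ref{lem:varyb}, and then $n_1,\tau_1$ from Lemma \ref{lem:varyg}. Choose $A$ with $cA>\tau_1$, where $c$ is as in Lemma \ref{lem:spec}, and let $\tau_2$ be the exponent given by Lemma \ref{lem:varyb}. Let $k$ be as in Definition \ref{def:NR}, so that $N=N(k)\ge n_1$. If \eqref{eq:caseB} holds, then $|k\cdot\omega|\ge N^{-\tau_2}$ for large $N$. Otherwise $\sum_{n\ge n_0}|l_n|\gamma_n\le CN^{-cA}$, and
\[
|k\cdot\omega|\ge N^{-\tau_1}-CN^{-cA}\ge N^{-\tau_1-1}
\]
for large $N$. It remains to increase $n_1$.
\end{proof}

\section{Low frequencies} \label{sec:low}

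In this section $(g,\beta)$ is non-resonant, $r\ge3$, and $n_1,\tau$ are given by Definition \ref{def:NR}. We introduce complex canonical coordinates by
\[
\eta=\sum_j\sqrt{2\omega_j}\,(\Re z_j)\,P^{-1/2}f_j,\qquad\psi=\sum_j\sqrt{2/\omega_j}\,(\Im z_j)\,P^{1/2}f_j .
\]
The quadratic part of $\cH$ is $\cH_2=\sum\omega_j|z_j|^2$. Put
\[
J_n:=|z_{2n-1}|^2+|z_{2n}|^2,\qquad|u|_\sigma^2:=\sum_nn^{2\sigma+1/2}J_n .
\]
The operator $\cA$ is positive and invertible, and $\cA-P|D|$ is smoothing. Hence $\|\cA^{\sigma/3}f\|_{L^2}\approx\|f\|_{H^\sigma}$, first for $\sigma\in3\N$ and then for all $\sigma\ge0$ by interpolation. So $|\cdot|_\sigma$ and $\|\cdot\|_\sigma$ are equivalent for $\sigma\ge\frac12$.

Let $\sfP_L$ be the projection onto the modes with $n(j)\le L$. The restriction of $\cH$ to its range has Hamiltonian vector field $\sfP_LF$. In the next lemma the important point is that $\mathtt a$ does not depend on $\sigma$.

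\begin{lemma} \label{lem:BNF}
There is $\mathtt a\ge1$ with the following property. For each $L$ there are a symplectic change of variables $\cT$ near $0$ in the range of $\sfP_L$, and a polynomial $\mathcal N$ which Poisson commutes with every $J_n$, $n\ge n_1$, such that for $\sigma\ge3$ and $|z|_\sigma\le C_\sigma^{-1}L^{-\mathtt a}$
\begin{gather*}
|\cT^{\pm1}(z)-z|_\sigma\le C_\sigma L^{\mathtt a}|z|_\sigma^2,\qquad|\mathrm d\cT^{\pm1}(z)w|_\sigma\le2|w|_\sigma,\\
|X_{\cH\circ\cT-\mathcal N}(z)|_\sigma\le C_\sigma L^{\mathtt a}|z|_\sigma^r .
\end{gather*}
Here $X_f$ is the Hamiltonian vector field of $f$, and $C_\sigma$ does not depend on $L$.
\end{lemma}

\begin{proof}
We complexify, treating $z$ and $\bar z$ as independent. Call a family of vector fields, indexed by $L$, \emph{moderate} if there is $b$ such that, for every $\sigma\ge3$, they are holomorphic and bounded by $C_\sigma L^b$ on $\{|z|_\sigma<C_\sigma^{-1}L^{-b}\}$. By Proposition \ref{prop:anal}, $\sfP_LF$ is moderate. The following operations preserve this property.
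\begin{itemize}
\item[(a)] Taking a homogeneous Taylor term. This follows from Cauchy's estimates.
\item[(b)] Multiplying the coefficients of a homogeneous polynomial field of degree less than $r$ by numbers bounded by $L^\tau$. Indeed, rescale the coordinates to make them orthonormal for $|\cdot|_\sigma$. The supremum of the field on the unit ball and its largest coefficient then agree up to a factor $C_rL^r$.
\item[(c)] Pulling back by the time-one flow of a moderate field which vanishes to second order. For some $b'$ independent of $\sigma$, this flow is $z+O(L^{b'}|z|_\sigma^2)$ and has differential $\mathrm{Id}+O(L^{b'}|z|_\sigma)$, on a ball of radius $C_\sigma^{-1}L^{-b'}$.
\end{itemize}

We perform the Birkhoff steps in degrees $3,\dots,r$. For a monomial $z^\alpha\bar z^{\alpha'}$ let $k=\alpha-\alpha'$. If $m_n=0$ for all $n\ge n_1$, the monomial commutes with the corresponding $J_n$, and we keep it. Otherwise $|k\cdot\omega|\ge L^{-\tau}$. The bracket with $\cH_2$ multiplies a monomial by $\pm\ii\,k\cdot\omega$. So the terms of the second kind are removed by the flow of the real polynomial obtained by dividing their coefficients by these numbers. By (a)--(c), the generators and the successive Hamiltonians have moderate vector fields.

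Let $\cT$ be the composition of these flows, and $\mathcal N$ the Taylor polynomial of degree $r$ of $\cH\circ\cT$. The field $X_{\cH\circ\cT-\mathcal N}$ is moderate and vanishes to order $r$, so the last bound follows from the Schwarz lemma.
\end{proof}

\begin{proposition} \label{prop:low}
For $s\ge6$ there is $C$ with the following property. Let $K\ge n_1$ be an integer and $L=K^2$. Let $u\in C([0,T];Z^s)$ be a solution with $\sup_t\|u(t)\|_s\le\varrho\le C^{-1}L^{-\mathtt a}$. Then, for $0\le t\le T$,
\[
|\sfP_Ku(t)|_s^2\le C\|u(0)\|_s^2+C\big(L^{\mathtt a}\varrho+TL^{\mathtt a}\varrho^{r-1}+TK^{6-s}\big)\varrho^2 .
\]
\end{proposition}

\begin{proof}
The Hamiltonian $\cH=\cH_2+O(\varrho^3)$ is conserved. This bounds the contribution of the modes with $n<n_1$ by $C\|u(0)\|_s^2+C\varrho^3$.

Let $\mathcal J=\sum_{n_1\le n\le K}n^{2s+1/2}J_n$ and $z=\sfP_Lu$. Then $z_t=\sfP_LF(z)+e$, where $e=\sfP_L(F(u)-F(\sfP_Lu))$. By Proposition \ref{prop:anal},
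\[
|e|_3\le C|u-\sfP_Lu|_{9/2}\le CL^{9/2-s}\varrho .
\]
The function $\zeta=\cT^{-1}(z)$ solves $\zeta_t=X_{\cH\circ\cT}(\zeta)+\mathrm d\cT^{-1}(z)e$. We have $\{\mathcal J,\mathcal N\}=0$, and
\[
|\mathrm d\mathcal J(\zeta)w|\le C\varrho\min(|w|_s,K^{s-3}|w|_3).
\]
Applying Lemma \ref{lem:BNF} with $\sigma=s$ and with $\sigma=3$, we obtain
\[
\Big|\frac{\mathrm d}{\mathrm dt}\mathcal J(\zeta)\Big|\le CL^{\mathtt a}\varrho^{r+1}+CK^{s-3}L^{9/2-s}\varrho^2,\qquad|\mathcal J(\zeta)-\mathcal J(z)|\le CL^{\mathtt a}\varrho^3 .
\]
Since $K^{s-3}L^{9/2-s}=K^{6-s}$, the claim follows by integration in time.
\end{proof}

\section{High frequencies} \label{sec:high}

This section requires no non-resonance assumption. We write $\Pi_{\le\mu}$, $\Pi_{\ge\Lambda}$, and so on, for the Fourier projections onto $|k|\le\mu$, $|k|\ge\Lambda$.

\begin{proposition} \label{prop:high}
Let $g>0$, let $\beta$ be admissible, and let $q\in\N$. There is $s_1(q)$ such that for $s\ge s_1(q)$ there is $C$ with the following property. Let $u\in C([0,T];Z^s)$ be a solution with $\sup_t\|u(t)\|_s\le\varrho\le C^{-1}$, and let $\Lambda\ge C$ be a power of $2$. Then, for $0\le t\le T$,
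\[
\|\Pi_{\ge\Lambda}u(t)\|_s^2\le\|u(0)\|_s^2+C\big(\varrho^{1/2}+\Lambda^{-1/2}+T\Lambda^{-q}\big)\varrho^2 .
\]
\end{proposition}

In the proof, $\lambda\ge\Lambda$ is a power of $2$, $n$ is an integer in $[\lambda/2,2\lambda]$, and $\mu:=\lambda^{2/3}$. No constant depends on $\lambda$, $n$, $T$ or $u$. We write $O(\lambda^{-\infty})$ for a quantity bounded by $C_i\lambda^{-i}$ for every $i$.

\subsection{Approximate solutions of the linearized system}

Let $\cC^i$ be the algebra of functions on $[0,T]\times\{|\Im x|\le1/\mu\}$ which are periodic and holomorphic in $x$ and of class $C^i$ in $(t,x)$, with the $C^i$ norm. Define
\[
B:=\Pi_{\le\mu}B(u),\quad V:=\Pi_{\le\mu}V(u),\quad\sfc:=\Pi_{\le\mu}\sfc(u),\qquad\cL:=\cL[\,|D|;B,V,\sfc].
\]
Differentiating $u_t=F(u)$ and using Proposition \ref{prop:anal}, we get $\|\partial_t^iu\|_{s-3i/2}\le C\varrho$ as long as $s-3i/2\ge3$. Also, $|\Pi_{\le\mu}f|\le C\|f\|_{H^1}$ on the strip. Set $J=2q+5$. If $s_1(q)$ is large, it follows that
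\begin{equation} \label{eq:coef}
B,\ V,\ \sfc-1=O(\varrho)\quad\text{in }\cC^{3J+3}.
\end{equation}

\begin{lemma} \label{lem:WKB}
For each $n$ and each sign there are a continuous complex function $\alpha(t)$ and a pair of functions in $\cC^1$,
\[
W=W_n^\pm=e^{\ii\phi_n}\big(nA_n,\ \mp\ii n^{3/2}A_n'\big),\qquad\phi_n=nx+nS_0+\sqrt n\,S_1,
\]
with the following properties.
\begin{itemize}
\item[i.] $S_0$ and $S_1$ do not depend on $n$, are real for real $x$, and are $O(\varrho)$ in $\cC^1$. The first component of $W$ has zero mean.
\item[ii.] In $\cC^0$ we have $A_n=1+A^{(0)}+n^{-1/2}A^{(1)}+O(n^{-1})$, where $A^{(0)}=O(\varrho)$ and $A^{(1)}=O(1)$ do not depend on $n$. The function $A_n'$ has an expansion of the same form.
\item[iii.] For $f\in\cC^0$ and $|k-n|\ge n/2$,
\[
|(e^{\ii\phi_n}f)_k|\le e^{-|k-n|/(2\mu)}\|f\|_{\cC^0}.
\]
\item[iv.] For some $\mathsf r=O(\lambda^{-q})$ in $\cC^0$, we have, in $L^2(\T)$,
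\[
W_t=\cL W+\ii\alpha W+(0,e^{\ii\phi_n}\mathsf r)+O(\lambda^{-\infty}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
On positive frequencies $|D|=D$. Let $\cL_+$ be obtained from $\cL$ by replacing $|D|$ with $D$. Put $\cD=\partial_t+V\partial_x$ and $\mathsf a=g+\cD B$. For a scalar function $f$ let $W[f]=(Df,\ \cD f+BDf)$. A direct computation gives
\begin{equation} \label{eq:scalar}
(\partial_t-\cL_+)W[f]=(0,\mathcal Mf),\qquad\mathcal M:=\cD^2+\mathsf aD+D\sfc D^2 .
\end{equation}
Set $\nu=\sqrt n$. We take $f=e^{\ii S}$, with
\[
S=-\int_0^t\alpha+nx+\sum_{j=0}^J\nu^{2-j}S_j(t,x),\qquad\alpha=\sum_{j=0}^J\nu^{3-j}\alpha_j(t),
\]
where the $S_j$ are periodic with zero mean. Write $p=S_x=\sum\nu^{2-j}p_j$, so that $p_0=1+\partial_xS_0$ and $p_j=\partial_xS_j$ for $j\ge1$. Then
\begin{equation} \label{eq:eik}
e^{-\ii S}\mathcal Me^{\ii S}=-(\cD S)^2+\ii\cD^2S+\mathsf ap+(p+D)\big(\sfc(p^2+Dp)\big)
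\end{equation}
is a Laurent polynomial in $\nu$. The coefficient of $\nu^6$ is $\sfc p_0^3-\alpha_0^2$. It vanishes, and $\av{p_0}=1$, if
\[
p_0=\frac{\sfc^{-1/3}}{\av{\sfc^{-1/3}}},\qquad\alpha_0=\pm\av{\sfc^{-1/3}}^{-3/2}.
\]
For $1\le j\le J$, the coefficient of $\nu^{6-j}$ is
\[
3\sfc p_0^2\,p_j-2\alpha_0\alpha_j-R_j .
\]
Here $R_j$ is a polynomial in $V,\mathsf a,\sfc$, the $S_i,\alpha_i$ with $i<j$, and their derivatives. It involves at most three derivatives of $B,V,\sfc,S_i,\alpha_i$. We put
\[
p_j=\frac{R_j+2\alpha_0\alpha_j}{3\sfc p_0^2},
\]
and choose $\alpha_j(t)$ so that $\av{p_j}=0$. This determines $S_j$. Since $R_1=-2\alpha_0(\partial_tS_0+Vp_0)$, both $S_0$ and $S_1$ are real for real $x$.

The recursion contains no integration in time. Each step is a locally Lipschitz operation in the algebras $\cC^i$ which loses at most three derivatives. When $B=V=0$ and $\sfc=1$, it gives $S_j=0$ and constant $\alpha_j$. Hence \eqref{eq:coef} implies that, in $\cC^3$,
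\[
S_j=O(\varrho),\qquad\alpha_0=\pm1+O(\varrho),\qquad\alpha_j=O(1).
\]
So \eqref{eq:eik} is $O(\nu^{5-J})=O(\lambda^{-q})$ in $\cC^0$. Define
\[
W:=e^{\ii\int_0^t\alpha}\,W[f]=e^{\ii\phi_n}\exp\Big(\ii\sum_{j\ge2}\nu^{2-j}S_j\Big)\big(p,\ \ii\cD S+Bp\big).
\]
Properties i and ii follow by expanding in $1/\nu$.

By i, $|\Im(nS_0+\sqrt nS_1)|\le n/(4\mu)$ on the strip when $\varrho$ is small. Moving the contour of integration to $\Im x=\operatorname{sgn}(n-k)/\mu$ gives iii. Since $n/\mu\ge\lambda^{1/3}/2$, property iii shows that $(\cL-\cL_+)W=O(\lambda^{-\infty})$. Now iv follows from \eqref{eq:scalar}.
\end{proof}

\subsection{Almost conservation of the wave actions}

We have not shown that $\alpha$ is real. Its imaginary part will cancel in the quotient
\[
\mathcal I_n^\pm:=\frac{|y|^2}{|\mathsf N|},\qquad\text{where}\quad y:=\Omega(u,W),\quad\mathsf N:=\frac1{2\ii}\Omega(W,\overline W).
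\]
By Lemma \ref{lem:WKB},
\begin{equation} \label{eq:yN}
y=-n\av{(\psi A_n\pm\ii\sqrt n\,\eta A_n')e^{\ii\phi_n}},\qquad\mathsf N=\pm n^{5/2}\big(1+O(\varrho+\lambda^{-1/2})\big).
\end{equation}
Let $u^\lambda$ be the part of $u$ with frequencies $\lambda/4\le|k|\le3\lambda$. By property iii, we may replace $u$ with $u^\lambda$ in $y$, at the cost of an error $O(\lambda^{-\infty})\varrho$. In particular $|y|\le C\lambda^{1-s}\varrho$.

\begin{lemma} \label{lem:action}
If $s_1(q)\ge3q+17$, then $|\partial_t\mathcal I_n^\pm|\le C\lambda^{-2s-3/2-q}\varrho^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:Ham} and properties iii and iv,
\begin{align}
\mathsf N_t&=-2(\Im\alpha)\mathsf N+O(\lambda^{1-q}),\label{eq:Nt}\\
y_t&=\ii\alpha y+\Omega(F(u)-\cL u,W)+O(\lambda^{-s-q})\varrho.\label{eq:yt}
\end{align}
As in Bony's paralinearization \cite{Bo}, we linearize around the low-frequency part of $u$. Let $v=\Pi_{\le\mu}u$ and $w=u-v$, so that $\|w\|_3\le\mu^{3-s}\varrho$. Let $\cL_v=\cL[\,|D|;B(v),V(v),\sfc(v)]$. Then
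\begin{align*}
F(u)-\cL u={}&\big[F(v)-\cL v\big]+\big[F'(v)-\cL_v\big]w\\
&+\big[F(u)-F(v)-F'(v)w\big]+\big[\cL_v-\cL\big]w .
\end{align*}
We pair each of the four terms with $W$.

\emph{First term.} We have $\|v\|_{Z^{3,1/\mu}}\le e\varrho$. By Proposition \ref{prop:anal}, the part of $F(v)$ with $|k|\ge n/2$ is $O(\lambda^{-\infty})\varrho$. The frequencies of $\cL v$ satisfy $|k|\le3\mu<n/2$. The part of $W$ with $|k|<n/2$ is $O(\lambda^{-\infty})$. So the pairing is $O(\lambda^{-\infty})\varrho$.

\emph{Second term.} Denote components by subscripts. Since $\av{W_1}=0$, constants in the second component of $F'(v)w$ do not contribute, and the pairing equals
\[
\big\langle\big(W_2-B(v)W_1\big)\,\big(G(v_1,\beta)-|D|\big)\big(w_2-B(v)w_1\big)\big\rangle .
\]
By Proposition \ref{prop:anal}, $B(v)$ is bounded in $\cC^0$. Lemma \ref{lem:bracket} with $\delta=1/\mu$, together with property iii, shows that this is $O(\lambda^{-\infty})\varrho$.

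\emph{Third and fourth terms.} The third term is $O(\|w\|_3^2)$ in $L^2$, by Proposition \ref{prop:anal}. The same proposition gives
\[
\|B(v)-B\|_{H^2}\le\|B(v)-B(u)\|_{H^2}+\|\Pi_{>\mu}B(u)\|_{H^2}\le C\mu^{3-s}\varrho,
\]
and likewise for $V$ and $\sfc$. So both terms are $O(\mu^{6-2s}\varrho^2)$ in $L^2$. Since $\|W\|_{L^2}\le C\lambda^{3/2}$, their pairing with $W$ is $O(\lambda^{11/2-4s/3}\varrho^2)$. This is $O(\lambda^{-s-q})\varrho$ for $s\ge3q+17$.

Thus \eqref{eq:yt} becomes $y_t=\ii\alpha y+O(\lambda^{-s-q})\varrho$. By \eqref{eq:Nt}, the terms containing $\alpha$ cancel in the derivative of $|y|^2/\mathsf N$. What remains is at most
\[
C\varrho^2\big(\lambda^{1-s}\lambda^{-s-q}\lambda^{-5/2}+\lambda^{2-2s}\lambda^{1-q}\lambda^{-5}\big)\le C\lambda^{-2s-3/2-q}\varrho^2.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:high}}

Choose $\chi\in C_c^\infty((\frac12,2))$ with $\chi\ge0$ and $\sum_{j\in\Z}\chi(2^{-j}\xi)=1$ for $\xi>0$. Put
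\begin{align*}
\mathcal E_\lambda&:=\sum_{\pm}\sum_{n>0}\chi(n/\lambda)\,n^{2s+1/2}\,\mathcal I_n^\pm,\\
\mathcal E_\lambda^0&:=\sum_{k\ne0}\chi(|k|/\lambda)\,|k|^{2s}\big(|k||\eta_k|^2+|\psi_k|^2\big).
\end{align*}
By Lemma \ref{lem:action}, $|\mathcal E_\lambda(t)-\mathcal E_\lambda(0)|\le CT\lambda^{-q}\varrho^2$. We claim that, at each time,
\begin{equation} \label{eq:compare}
|\mathcal E_\lambda-\mathcal E_\lambda^0|\le C(\varrho^{1/2}+\lambda^{-1/2})\|u^\lambda\|_s^2+C\lambda^{-1}\varrho^2 .
\end{equation}

We start from \eqref{eq:yN}, with $u$ replaced by $u^\lambda$. Lemma \ref{lem:frame} implies the bound $\sum_{\lambda/2\le n\le2\lambda}|\av{fe^{\ii\phi_n}}|^2\le C\|f\|_{L^2}^2$. Apply it to $fA^{(0)}$ and $fA^{(1)}$, and estimate the $O(n^{-1})$ remainder in Lemma \ref{lem:WKB} term by term. This gives
\[
\sum_{\lambda/2\le n\le2\lambda}|\av{f(A_n-1)e^{\ii\phi_n}}|^2\le C(\varrho+\lambda^{-1/2})^2\|f\|_{L^2}^2,
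\]
and the same for $A_n'$. Up to the error in \eqref{eq:compare}, we may therefore replace $A_n$ and $A_n'$ by $1$, and $|\mathsf N|$ by $n^{5/2}$. Now expand the square, and apply Lemma \ref{lem:frame} with the cutoffs $\xi^{2s+i/2}\chi(\xi)$, $i=0,1,2$. This replaces $\phi_n$ by $nx$, and leaves
\[
\sum_\pm\sum_{n>0}\chi(n/\lambda)n^{2s}|\psi_{-n}\pm\ii\sqrt n\,\eta_{-n}|^2=\mathcal E_\lambda^0,
\]
because $u$ is real. This proves \eqref{eq:compare}.

Finally we sum over all powers of two $\lambda\ge\Lambda$. Since
\[
\|\Pi_{\ge\Lambda}u\|_s^2\le\sum_\lambda\mathcal E_\lambda^0\le\|u\|_s^2,\qquad\sum_\lambda\|u^\lambda\|_s^2\le C\varrho^2,
\]
the proposition follows.\qed

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof}

By Remark \ref{rem:scale} and Proposition \ref{prop:NR}, it suffices to treat a non-resonant pair $(g,\beta)$. The system is invariant under $(t,\eta,\psi)\mapsto(-t,\eta,-\psi)$, so we only consider $t\ge0$.

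Given $M$, we choose the parameters in the following order. Take $r=M+2$, and let $\mathtt a$ be given by Lemma \ref{lem:BNF}. Take an integer $q\ge8\mathtt a(M+1)$. Then take $s_0\ge\max(s_1(q),q+6)$, large enough for (LWP), and fix $s\ge s_0$. For small $\epsilon$, let $\Lambda$ be the largest power of $2$ not exceeding $\epsilon^{-1/(8\mathtt a)}$, and put $K=\Lambda^2$, $L=K^2$. Then
\begin{equation} \label{eq:scales}
L^{\mathtt a}\le\epsilon^{-1/2},\qquad K^{6-s}\le\Lambda^{-q}\le2^q\epsilon^{M+1}.
\end{equation}

Let $C_1\ge2$, and assume that $\|u(t)\|_s\le\varrho:=C_1\epsilon$ on $[0,T]$, with $T\le\epsilon^{-M}$. The spectral and Fourier projections are related by
\begin{align*}
|(1-\sfP_K)u|_s&\le C\|\Pi_{\ge\Lambda}u\|_s+CK^{-1}\|\Pi_{<\Lambda}u\|_{s+1}\\
&\le C\|\Pi_{\ge\Lambda}u\|_s+C\Lambda^{-1}\varrho .
\end{align*}
For $\epsilon$ small, Propositions \ref{prop:low} and \ref{prop:high} apply. They give a constant $C_0\ge1$, independent of $C_1$, $T$ and $\epsilon$, such that on $[0,T]$
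\[
\|u(t)\|_s^2\le C_0\epsilon^2+C_0\big(L^{\mathtt a}\varrho+TL^{\mathtt a}\varrho^{M+1}+T\Lambda^{-q}+\varrho^{1/2}+\Lambda^{-1/2}\big)\varrho^2 .
\]
Fix $C_1=2\sqrt{C_0}$. By \eqref{eq:scales}, the bracket tends to $0$ with $\epsilon$, uniformly in $T\le\epsilon^{-M}$. So for $\epsilon\le\epsilon_0$ we obtain the improved bound $\|u(t)\|_s^2\le\varrho^2/2$ on $[0,T]$. By (LWP) and continuity, the solution exists and satisfies $\|u(t)\|_s\le C_1\epsilon$ up to time $\epsilon^{-M}$.\qed

\section{The case with even bottom} \label{sec:even}

We now prove Theorem \ref{thm:even}. If $\beta$ is even, then \eqref{eq:WW} commutes with $x\mapsto-x$, and even data give even solutions. We restrict $\cH$ and $\cA$ to even functions.

On this subspace the eigenvalues $(\omega_n^\infty)^2$ of $P|D|$ are simple. The proof of Lemma \ref{lem:spec} gives one frequency $\omega_n^{\mathrm{ev}}$ in place of each pair, and it satisfies the estimates stated there for $\bar\omega_n$. The proof of Lemma \ref{lem:varyg} uses only these estimates and Rellich's theorem. It therefore applies with $\omega_n^{\mathrm{ev}}$ in place of $\bar\omega_n$ and with $l=0$. Thus, for almost every $g$ and every $r$, there are $n_1,\tau$ such that
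\[
|m\cdot\omega^{\mathrm{ev}}|\ge N^{-\tau}\qquad\text{if }|m|\le r\text{ and }N=\max\{n:m_n\ne0\}\ge n_1 .
\]
This is Definition \ref{def:NR} for the restricted system, and it has been obtained without moving the bottom. Sec. \ref{sec:low} now applies with $J_n=|z_n|^2$, and Secs. \ref{sec:high} and \ref{sec:proof} are unchanged.\qed

\appendix

\section{Sublevel sets} \label{app:sub}

\begin{lemma} \label{lem:sub1}
Let $U$ be a compact interval, let $f\in C^{r+1}(U)$ be real, and let $0<\delta\le1$. Assume that $|f^{(i)}|\le C_0$ for $1\le i\le r+1$, and that $\max_{1\le i\le r}|f^{(i)}|\ge\delta$ at every point. Then, for $0<\varepsilon\le\delta$,
\[
|\{|f|<\varepsilon\}|\le C(r,C_0,|U|)\,\delta^{-1}(\varepsilon/\delta)^{1/r}.
\]
\end{lemma}

\begin{proof}
Divide $U$ into $O(1/\delta)$ intervals, on each of which $|f^{(i)}|\ge\delta/2$ for a single $i$. On such an interval the sublevel set has measure at most $C_i(\varepsilon/\delta)^{1/i}$, by the classical estimate in \cite[Sec. 2]{CCW}.
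\end{proof}

\begin{lemma} \label{lem:sub2}
Let $f$ be a real Lipschitz function on a compact interval, with $f'$ of bounded variation. Then
\[
|\{|f|<\varepsilon,\ |f'|\ge\delta\}|\le\varepsilon\delta^{-2}\big(2\sup|f'|+\operatorname{Var}f'\big).
\]
\end{lemma}

\begin{proof}
Let $\tilde f=\max(-\varepsilon,\min(f,\varepsilon))$. Then $\int_{\{|f|<\varepsilon\}}|f'|^2=\int f'\tilde f'$. Integrate by parts and use $|\tilde f|\le\varepsilon$.
\end{proof}

\section{An almost orthogonality lemma} \label{app:frame}

The following fact is close to \cite[Lemma 5.4]{ABH}.

\begin{lemma} \label{lem:frame}
Let $\chi\in C_c^\infty((0,\infty))$. Let $S_0,S_1\in C^1(\T)$ be real, with $|S_0'|,|S_1'|\le\varepsilon\le\frac12$, and let $\phi_n=nx+nS_0+\sqrt nS_1$. For $\lambda\ge1$ and $f,\tilde f\in L^2$,
\begin{multline*}
\Big|\sum_{n>0}\chi(n/\lambda)\Big(\av{fe^{\ii\phi_n}}\overline{\av{\tilde fe^{\ii\phi_n}}}-f_{-n}\overline{\tilde f_{-n}}\Big)\Big|\\
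\le C_\chi(\varepsilon^{1/2}+\lambda^{-1})\|f\|_{L^2}\|\tilde f\|_{L^2}.
\end{multline*}
\end{lemma}

\begin{proof}
The sesquilinear form on the left has kernel
\[
\mathsf K(x,y)=\sum_n\chi(n/\lambda)\big(e^{\ii(\phi_n(x)-\phi_n(y))}-e^{\ii n(x-y)}\big).
\]
Choose representatives with $\rho:=|x-y|\le\pi$. The two phases differ by $O(\varepsilon\lambda\rho)$, so $|\mathsf K|\le C\varepsilon\lambda^2\rho$.

The sum of the first exponentials equals $\sum_na(n)e^{\ii n\vartheta}$, where
\[
\vartheta=x-y+S_0(x)-S_0(y),\qquad a(\xi)=\chi(\xi/\lambda)e^{\ii\sqrt\xi\,(S_1(x)-S_1(y))}.
\]
We have $\rho/2\le|\vartheta|\le3\pi/2$ and $|a^{(4)}|\le C(\lambda^{-1}+\rho\lambda^{-1/2})^4$. Four summations by parts bound this sum by $C\lambda(\lambda\rho)^{-4}+C\lambda^{-1}$. The second sum is the special case $S_0=S_1=0$. Therefore
\[
|\mathsf K|\le C\lambda\min\big(\varepsilon\lambda\rho,(\lambda\rho)^{-4}\big)+C\lambda^{-1}.
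\]
The integral of the right-hand side in either variable is $O(\varepsilon^{3/5}+\lambda^{-1})$, and Schur's test concludes the proof.
\end{proof}

\end{document}
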